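\documentclass[a4paper,11pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title{Band complexes and the largest acylindrical action of $\mathrm{Out}(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{de}{Definition}[section]
\newtheorem{thmbis}{Theorem}
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Mc}{\mathrm{Mc}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\ZS}{\mathcal{Z}\mathrm{S}}
\newcommand{\dep}{\mathrm{depth}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{^{-1}}
\newcommand{\ol}{\overline}
\newcommand{\grp}[1]{\langle #1\rangle}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calp}{\mathcal{P}}
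\newcommand{\calr}{\mathcal{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bH}{\mathbf{H}}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $N\ge 3$, the group $\Out(F_N)$ acts acylindrically on the hyperbolic graph of splittings of $F_N$ over trivial or maximal cyclic subgroups. This action dominates every acylindrical action of $\Out(F_N)$ on a hyperbolic space. Thus $\Out(F_N)$ has a largest acylindrical action, and in particular a universal one.

The proof adapts the pruning of band complexes, which shows that the dual lamination of an $\mathbb{R}$-tree has finitely many orbits of singular leaves. Here the $\mathbb{R}$-tree is replaced by a pair of distant simplicial trees. Lengths are replaced by an algebraic measure of size, which varies in a Lipschitz way on the graph of splittings.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

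Bowditch proved that the mapping class group of a surface acts acylindrically on its curve graph \cite{Bow08}. Moreover, every other acylindrical action of this group on a hyperbolic space coarsely factors through the curve graph \cite{ABO19,ABD21}. Several hyperbolic graphs have been proposed as analogues of the curve graph for $\Out(F_N)$. Our goal is to show that one of them has both of these properties.

Recall that an isometric action of a group is \emph{acylindrical} if for every $r$ there are $L$ and $n$ such that, whenever $d(x,y)\ge L$, at most $n$ elements move both $x$ and $y$ by at most $r$.

\paragraph*{The cyclic splitting graph.}
Let $\ZS$ be the graph whose vertices are the splittings of $F_N$ with trivial or maximal cyclic edge groups, two of them being adjacent when they have a common refinement. Mann proved that the cyclic splitting graph is hyperbolic \cite{Man14}, and Horbez treated the present version \cite{Hor16}. Allowing all cyclic edge groups gives a different graph, which we do not study.

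The graph $\ZS$ lies between the free splitting graph and the free factor graph. The action on the free splitting graph is not acylindrical, because some loxodromic elements have large centralizers \cite{HM19}. On the free factor graph, Bestvina and Feighn proved that loxodromic elements satisfy WPD, a non-uniform version of acylindricity along a single axis \cite{BF14}. Gupta and Wigglesworth described the loxodromic elements of the cyclic splitting graph and showed that their centralizers are virtually cyclic \cite{GW19}. To our knowledge, even WPD was not known for these elements in general.

\begin{thmbis}\label{intro-acyl}
For all $N\ge 3$, the action of $\Out(F_N)$ on $\ZS$ is acylindrical.
\end{thmbis}

\paragraph*{Largest acylindrical actions.}
An element of a group is \emph{generalized loxodromic} if it is loxodromic in some acylindrical action on a hyperbolic space. An acylindrical action on a hyperbolic space is \emph{universal} if all such elements are loxodromic. Osin asked whether universal actions always exist \cite{Osi16}, and Abbott found a finitely generated group without one \cite{Abb16}. A stronger requirement is the existence of a \emph{largest} cobounded acylindrical action, in the sense of Abbott--Balasubramanya--Osin \cite{ABO19}. Hierarchically hyperbolic groups have one \cite{ABD21}. The group $\Out(F_N)$ is not hierarchically hyperbolic, and both questions have remained open for it.

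\begin{thmbis}\label{intro-largest}
Let $N\ge 3$, and let $\Out(F_N)$ act acylindrically on a hyperbolic geodesic space $Y$. Then there is a coarsely equivariant, coarsely Lipschitz map $\ZS\to Y$.
\\ Thus the action on $\ZS$ is the largest acylindrical action of $\Out(F_N)$, and an outer automorphism is generalized loxodromic if and only if it is loxodromic on $\ZS$.
\end{thmbis}

It follows for instance that every loxodromic element of $\ZS$ is Morse in $\Out(F_N)$, whether or not it is fully irreducible \cite{Sis16}. Also, every subgroup with unbounded orbits in $\ZS$ is virtually cyclic or acylindrically hyperbolic \cite{Osi16}.

\paragraph*{Band complexes and singular leaves.}
Our starting point is the study of dual laminations by Guirardel and Horbez \cite{GH19}, which extends work of Coulbois, Hilion and Lustig \cite{CHL09,CH14}. They realize the lamination dual to an $\mathbb{R}$-tree in a band complex, identify this complex with the core of a product of two trees, and prune its leaves. Pruning produces simplicial trees to which the leaves lift. These trees have boundedly many orbits of branch points, and this leads to the finiteness of the number of orbits of leaves with three ends \cite[Theorem~1]{GH19}.

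We use the same mechanism to study the automorphisms that almost fix two simplicial trees $R$ and $T$ which are far apart in $\ZS$. In a limit where $d(R,T)$ tends to infinity, the leaves of the core of $R\times T$ branch along finitely many orbits of \emph{singular directions} (Theorem~\ref{finite-singular}). The automorphisms permute these orbits.

\paragraph*{Depth.}
The difficulty is that balls in $\ZS$ give no control on lengths, so there is no useful limiting $\mathbb{R}$-tree. We measure segments by their \emph{depth} instead. A segment has depth at least $k+1$ if it contains translates of one segment of depth $k$, by elements whose differences generate a non-cyclic subgroup that is elliptic in no splitting. One step in $\ZS$ costs at most one unit of depth (Lemma~\ref{lipschitz}). Conversely, distance in $\ZS$ creates depth (Proposition~\ref{progress}).

These two statements play the role of the nesting lemma of Masur and Minsky \cite{MM99}. The second one is modelled on the work of Handel and Mosher on filling paths in free splittings \cite{HM22,HM25}. So is the uniform lower bound on translation lengths that we deduce from it (Proposition~\ref{translation}).

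\paragraph*{From singular directions to acylindricity.}
If acylindricity fails, we obtain a large limiting group of automorphisms which fixes a singular direction. We show that this group is ordered by its action on the germ of that direction, and that every positive element translates by a definite amount towards $R$. This bounds the number of elements with a given displacement.

The use of finitely many asymptotic classes to control a group of symmetries is classical in symbolic dynamics \cite{DDMP16,EM22}. A lower bound on translation lengths is also a step towards acylindricity in \cite{BBR25}, for graphs related to the curve graph.

\paragraph*{Organization of the paper.}
Section~\ref{sec-background} collects the results that we quote. Depth is defined in Section~\ref{sec-depth} and compared with distances in Section~\ref{sec-progress}. Section~\ref{sec-pruning} describes the pruning process. Singular directions are studied in Section~\ref{sec-singular}. Theorems~\ref{intro-acyl} and~\ref{intro-largest} are proved in Sections~\ref{sec-acyl} and~\ref{sec-largest}.

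\section{Background and notations}\label{sec-background}

We fix $N\ge 3$ and write $F=F_N$. Constants are allowed to depend on $N$.

\paragraph*{Splittings.}
A \emph{splitting} is a minimal action of $F$, without inversions, on a simplicial tree which is not a point, with trivial or maximal cyclic edge stabilizers. It is a \emph{free splitting} if edge stabilizers are trivial. Vertices of valence $2$ are allowed. The other vertices are \emph{natural}, and they cut the tree into \emph{natural edges}. A free splitting has at most $3N$ orbits of natural edges, and a natural edge contains at most one edge from each orbit. A \emph{Cayley tree} is the Cayley graph of a basis of $F$.

The vertices of $\ZS$ are the splittings up to equivariant homeomorphism, and $d$ denotes the distance in $\ZS$. The one-edge splittings span a quasi-isometric subgraph. Every splitting is compatible with a free splitting \cite{Hor17}, so Cayley trees are coarsely dense in $\ZS$. When a construction yields a non-minimal tree, the corresponding vertex of $\ZS$ is its minimal subtree. If $\alpha\in\Aut(F)$ represents $\gamma\in\Out(F)$, we also write $\alpha$ for the $\alpha$-equivariant isomorphism $S\to\gamma S$.

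\paragraph*{Foldable maps.}
Let $f:S\to S'$ be an equivariant map between free splittings, sending edges to edges. A path is \emph{legal} if $f$ is injective on it. The map $f$ is \emph{foldable} if every vertex lies in the interior of a legal path. In this case natural edges are legal, and every legal segment extends to a legal line.

Whether or not it is foldable, $f$ factors as a finite sequence of folds. At each step one may fold any two adjacent edges with the same image; such edges lie in distinct orbits. The trees before and after a fold are compatible, since both are collapses of the tree obtained by folding halfway. If $f$ is foldable, so are the maps between intermediate trees, and we call the sequence a \emph{fold path}.

\paragraph*{Sides of an edge.}
An edge $e$ cuts a splitting $S$ into two subtrees $S^+$ and $S^-$. Let $\Lambda^\pm\subseteq\partial F$ be the limit set of $\{g\in F\mid gv\in S^\pm\}$, where $v$ is any vertex. The \emph{sides} of $e$ are the disjoint sets $e^\pm=\partial F\setminus\Lambda^\mp$. They partition $\partial F$ if $S$ is a free splitting. They are unchanged when other edges are collapsed.

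A set $\Omega\subseteq\partial F$ \emph{spans} $e$ if it meets both sides of $e$. Sides are nested along segments, so the edges of $S$ spanned by $\Omega$ form a subtree. For example, a line in a free splitting consists of the edges spanned by its pair of endpoints.

\begin{de}[\textbf{\emph{Implied edges}}]
Let $\cale$ be a set of edges of a splitting. An edge $e$ of any splitting is \emph{implied} by $\cale$ if every subset of $\partial F$ which spans all edges of $\cale$ also spans $e$.
\end{de}

Implication is transitive and equivariant. If $I$ is a segment in a Cayley tree $T$, then $e$ is implied by $I$ if and only if it is spanned by the endpoints of every line containing $I$. In particular, the only edges of $T$ implied by $I$ are those of $I$.

\paragraph*{Quoted results.}
We will use the following three theorems.

\begin{theo}[Mann \cite{Man14}, Horbez \cite{Hor16}]\label{hyperbolic}
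The graph $\ZS$ is hyperbolic. Every fold path is at uniformly bounded Hausdorff distance from a geodesic joining its endpoints.
\end{theo}

For a subgroup $H\subseteq F$, the \emph{McCool group} $\Mc(H)\subseteq\Out(F)$ consists of the outer classes of automorphisms that fix $H$ pointwise.

\begin{theo}[Guirardel--Levitt {\cite[Section~7]{GL15a}}, \cite{GL15b}]\label{mccool}
If $H$ is finitely generated, then $\Mc(H)$ is infinite if and only if $H$ is elliptic in some splitting.
\\ There is a uniform bound on the length of a strictly decreasing chain of McCool groups.
\end{theo}

\begin{theo}[Train tracks; see \cite{HM25}, based on \cite{BH92,FM15}]\label{traintrack}
Let $\alpha\in\Aut(F)$ represent a loxodromic isometry of the free splitting graph. There are a free splitting $S$ and an $\alpha$-equivariant map $g:S\to S$ such that $g$ sends natural vertices to natural vertices, all iterates of $g$ are foldable after subdivision, and the transition matrix of $g$ on orbits of natural edges is primitive.
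\end{theo}

\section{Depth}\label{sec-depth}

\begin{de}[\textbf{\emph{Filling sets, towers, depth}}]
A finite set $A\subseteq F$ is \emph{filling} if the group $\grp{AA\m}$ is not cyclic and is elliptic in no splitting.
\\ A \emph{tower of height $k\ge0$} in a splitting is a set of edges of the form $A_k\cdots A_1\eps$, where $\eps$ is an edge and all $A_i$ are filling.
\\ The \emph{depth} of a finite set of edges is the largest height of a tower that it contains. The empty set has depth $-\infty$.
\end{de}

The class of filling sets is invariant under automorphisms, under left and right translations, and under inversion. A filling set has at least three elements. Since $F$ is torsion-free, multiplying a finite set of edges of a free splitting by a filling set increases its cardinality. So depths are finite in free splittings.

\begin{lemma}\label{lipschitz}
Let $S,S'$ be splittings with $d(S,S')\le r$. Every tower of height $k+r$ in $S$ implies a tower of height $k$ in $S'$.
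\end{lemma}

\begin{proof}
By induction we can assume that $r=1$. Write the tower as $A_{k+1}\cdots A_1\eps$, and consider the convex hull of $A_1\eps$ in a common refinement of $S$ and $S'$. If this hull were collapsed to a vertex $p$ of $S'$, then $a\m p$ would be the image of $\eps$ for every $a\in A_1$. Then $A_1A_1\m$ would fix $p$, which is excluded. So the hull contains an edge $\eps'$ of $S'$. This edge is implied by $A_1\eps$, and the required tower is $A_{k+1}\cdots A_2\eps'$.
\end{proof}

\begin{lemma}\label{segments}
The following hold in every free splitting.
\begin{enumerate}
\item Let $A$ be filling, and let $W$ be a segment whose translates $aW$, $a\in A$, lie on a common line. Then two of these translates have no common edge. Hence a segment of depth $\ge k+j$ contains $2^j$ translates of one segment of depth $\ge k$, no two of which share an edge.
\item If a segment is the union of two segments of depth $\le s$, its depth is $\le s+1$.
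\item A segment of depth $\ge1$ meets every orbit of edges. A segment of depth $\ge3$ contains a translate of every natural edge.
\item If the axis of a hyperbolic element $g$ has a fundamental domain of depth $\le s$, then all segments in this axis have depth $\le s+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Assume that the translates pairwise share an edge. If $aW$ and $a'W$ had opposite orientations, then $a'a\m$ would reflect their intersection. Its square would fix an edge, which is impossible. So all translates have the same orientation. Let $a_0W$ be the first one. Two elements $g=aa_0\m$ and $g'=a'a_0\m$ translate $a_0W$ along the line by less than its length. Therefore $gg'$ and $g'g$ agree on the first edge of $a_0W$, and $gg'=g'g$. So $\grp{AA\m}$ is cyclic, a contradiction. The second sentence follows by induction on $j$.

2. This follows from Assertion~1 with $j=1$.

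3. If a segment containing $A\eps$ misses an orbit of edges, collapse all other orbits. Then $AA\m$ fixes a vertex, so $A$ is not filling. By Assertion~1, a segment of depth $\ge3$ thus contains three translates of each edge. It then contains the whole natural edge through the middle one.

4. By Assertion~2, a subsegment of the axis of depth $\ge s+3$ is longer than two periods. An element sending such a subsegment into the axis conjugates $g$ to $g^{\pm1}$, so it lies in the maximal cyclic subgroup containing $g$. Hence the axis contains no tower of height $s+4$.
\end{proof}

The next lemma is our substitute for bounded cancellation.

\begin{lemma}\label{localization}
Let $f:S\to S'$ be foldable, let $D=d(S,S')$, and let $\ell$ be a legal line, identified with $f(\ell)$. Let $U\subseteq\ell$ be a segment whose depth in one of the two trees is at least $D+k+2$, with $k\ge0$.
\\ Then $U$ implies a tower of height $k$ in the other tree which is contained in $U$.
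\end{lemma}

\begin{proof}
The segment $U$ contains a set $A''A'B$, where $B$ is a tower of height $D+k$ and $A',A''$ are filling sets containing $1$. By Lemma~\ref{lipschitz}, $B$ implies a tower $V$ of height $k$ in the other tree. For $a\in A''A'$, the tower $aV$ is implied by $U$, so it lies on $\ell$.

Let $W\subseteq S'$ be the convex hull of the images of $B$ and $V$. All translates $aW$ with $a\in A''A'$ lie on $f(\ell)$. By Lemma~\ref{segments}(1), applied twice, four of them have pairwise no common edge. Each of the four contains an edge of $U$, so the two middle ones are contained in $U$.
\end{proof}

\section{Distance creates depth}\label{sec-progress}

The main result of this section is the following.

\begin{prop}\label{progress}
There is an integer $C\ge1$ with the following property. Let $f:S\to S'$ be foldable, with $d(S,S')\ge C$.
\\ Then $S$ has a natural edge $E$ such that, for every natural edge $E'$ of $S'$, the set $\{g\in F\mid gE'\subseteq f(E)\}$ is filling.
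\end{prop}

\subsection{Labelled folds}

\begin{lemma}\label{labels}
Let $f:S\to S'$ be foldable. Suppose that a non-empty invariant set of edges of $S'$ is equivariantly labelled in one of the following ways:
\begin{itemize}
\item[(a)] by vertices of a splitting $Z$;
\item[(b)] by the $F$-invariant labels $1$ and $2$, both of which occur.
\end{itemize}
Pull the labels back to $S$. If the label changes at most $n$ times along each natural edge of $S$, then $d(S,S')$ is bounded in terms of $n$.
\end{lemma}

\begin{proof}
Collapse the unlabelled edges in both trees, and factor the induced map into folds $S_0\to S_1\to\dots\to S_l$. All edges of these trees are labelled. Call a vertex \emph{marked} if its stabilizer is nontrivial or its incident edges do not all have the same label. An unnatural vertex of $S_0$ comes from an arc or a point in the interior of a natural edge of $S$. So the number of orbits of marked vertices in $S_0$ is bounded in terms of $n$.

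A fold identifies two edges $[w,v]$ and $[w,v']$ with the same label. Call it \emph{exceptional} if $v$ and $v'$ are in the same orbit, or are both marked. In the first case, the first Betti number of the quotient graph drops, and at most one marked orbit is created. No other fold increases the number of marked orbits, and the remaining exceptional folds decrease it. So the number of exceptional folds is bounded in terms of $n$, whatever the order of the folds.

\emph{Case (a).} For each vertex $v$ of $S_t$, let $Z_v\subseteq Z$ be the convex hull of the labels of the edges at $v$. Blow up $v$ into $Z_v$, attaching each edge at its label, and then collapse the edges of $S_t$. Call the result $Z_t$. It maps to $Z$, so it has no global fixed point. Its edge stabilizers are intersections of edge stabilizers of $Z$ with free factors, so they are trivial or maximal cyclic. Thus $Z_t$ defines a vertex of $\ZS$ at distance at most $1$ from $S_t$.

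In a non-exceptional fold, one of the two vertices, say $v$, is unmarked. Then $Z_v$ is a point, which is already identified in $Z_t$ with a point of $Z_{v'}$. The fold changes neither the stabilizer of $v'$ nor the set of labels at $v'$. Hence $Z_{t+1}=Z_t$. For an exceptional fold we have $d(Z_t,Z_{t+1})\le3$. This bounds $d(S,S')$.

\emph{Case (b).} Perform the folds in phases: first fold edges labelled $1$ for as long as possible, then edges labelled $2$, and so on. During a phase with label $i$, the free splitting obtained by collapsing the edges labelled $i$ is constant. So each phase moves by at most $2$ in $\ZS$.

A non-exceptional fold with label $i$ creates no new pair of adjacent edges with the other label. Hence every phase, except possibly the first and the last, contains an exceptional fold. This bounds the number of phases.
\end{proof}

\begin{lemma}\label{one-over-all}
If $f:S\to S'$ is foldable and $d(S,S')$ is large enough, then the image of some natural edge of $S$ meets every orbit of edges of $S'$.
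\end{lemma}

This is part of the Two Over All Theorem of \cite{HM22}. We include a short proof.

\begin{proof}
Let $(S_t)$ be a fold path for $f$. Let $c(t)\le3N$ be the least number of orbits of natural edges of $S$ whose images cover $S_t$. This number is non-increasing in $t$. It suffices to bound $d(S_s,S_t)$ when $s<t$ and $c(s)=c(t)\ge2$.

Choose $c(s)$ orbits whose images cover $S_s$. Let $V$ be one of them, and let $U$ be the union of the others. Neither $U$ nor $V$ covers $S_t$. Give the label $1$ to an orbit of edges of $S_t$ missed by $U$, and the label $2$ to an orbit missed by $V$.

In $S_s$, the edges labelled $2$ lie in the image of $U$, and those labelled $1$ do not. The image of $U$ in $S_s/F$ has at most $3N$ components. So the label changes boundedly many times along each natural edge, and Lemma~\ref{labels} applies.
\end{proof}

\subsection{Filling sets of returns}

\begin{lemma}\label{noncyclic}
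Let $P$ be a segment and $\eps$ an edge in a free splitting, and let $A=\{g\mid g\eps\subseteq P\}$. If $H=\grp{AA\m}$ is elliptic in no splitting, then $A$ is filling.
\end{lemma}

\begin{proof}
Collapse all edges outside the orbit of $\eps$, and let $Y$ be the image of $H\cdot P$. This is a subtree, and $gY$ shares an edge with $Y$ only if $g\in H$. So the translates of $Y$ form a transverse covering. Its skeleton \cite{Gui04} is the bipartite tree in which each translate of $Y$ is joined to the vertices that it shares with other translates.

Suppose that $H$ is cyclic. Since it is not elliptic, it meets all vertex stabilizers trivially. The skeleton is then a free splitting in which $H$ is elliptic, a contradiction.
\end{proof}

\begin{lemma}\label{returns}
Let $f:S\to S'$ be foldable, let $\eps$ be an edge of $S'$, and let $P\subseteq S$ be a legal segment which meets every orbit of edges in $f\m(F\eps)$. If $d(S,S')$ is large enough, then $A=\{g\mid g\eps\subseteq f(P)\}$ is filling.
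\end{lemma}

\begin{proof}
Otherwise, by Lemma~\ref{noncyclic}, $AA\m$ fixes a vertex $p$ in a splitting $Z$. Label the edge $g\eps$ by $ga\m p$, which does not depend on $a\in A$. In $S$, all labelled edges of $gP$ then have the label $gp$. The translates of $P$ cover the labelled edges, so the label can only change across an endpoint of a translate of $P$. This happens at most twice along a natural edge, and Lemma~\ref{labels} bounds $d(S,S')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{progress}]
Factor $f$ into foldable maps $S\to S_1\to S_2\to S'$ with large distances between consecutive trees. By Lemma~\ref{one-over-all}, the image in $S_1$ of some natural edge $E$ meets every orbit of edges. By Lemma~\ref{returns}, its image $P$ in $S_2$ contains at least three edges from each orbit.

Choose an edge $\eps\subseteq E'$. Let $P'$ be the part of $P$ lying strictly between the first and the last edge that map into $F\eps$. Lemma~\ref{returns} applies to $P'$. Each translate $g\eps$ in the image of $P'$ lies between two other translates of $\eps$ in $f(E)$, so $gE'\subseteq f(E)$.
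\end{proof}

\subsection{Translation lengths}

\begin{prop}\label{translation}
There is $\tau>0$ such that every element of $\Out(F)$ which is loxodromic on $\ZS$ has stable translation length at least $\tau$.
\end{prop}

\begin{proof}
Let $\gamma$ be loxodromic on $\ZS$, hence also on the free splitting graph. Take $\alpha$ and $g:S\to S$ as in Theorem~\ref{traintrack}, and let $E_1,\dots,E_n$ represent the orbits of natural edges. Since $n\le3N$, after passing to a bounded power we can assume that the transition matrix is positive. After changing the representatives $\alpha$ and $E_b$, we can assume that $g(E_1)$ contains every $E_b$.

Let $A^j_{ab}=\{h\mid hE_b\subseteq g^j(E_a)\}$. This set consists of the products
\begin{equation}\label{products}
\alpha^{j-1}(h_1)\,\alpha^{j-2}(h_2)\cdots h_j,\qquad h_i\in A^1_{a_{i-1}a_i},\quad a_0=a,\quad a_j=b.
\end{equation}
Let $H_j$ be the group generated by all $\alpha^i(A^1_{ab})$ with $0\le i<j$. It contains every $A^j_{ab}$. By Proposition~\ref{progress}, for large $j$ it is not cyclic and $\Mc(H_j)$ is finite. Already $H_2$ is not cyclic, for otherwise all $H_j$ would lie in one $\alpha$-invariant maximal cyclic subgroup.

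By Theorem~\ref{mccool}, there is a bounded $c\ge2$ with $\Mc(H_c)=\Mc(H_{c+1})$. This group is contained in its conjugate $\Mc(\alpha H_c)$, hence equal to it by the chain condition. So it equals $\Mc(\alpha^iH_{c+1})$ for all $i$.

Consecutive groups $\alpha^iH_{c+1}$ have non-abelian intersection. Thus the representatives of an element of $\Mc(H_c)$ that fix these groups pointwise all coincide. It follows that $\Mc(H_c)=\Mc(H_j)$ for all $j\ge c$. Therefore $\Mc(H_c)$ is finite, and $H_c$ is elliptic in no splitting.

Let $A=A^{c+2}_{11}$. Recall that $1\in A^1_{1b}$ for all $b$. By \eqref{products}, the set $A$ contains $1$, $\alpha^i(h')$ and $\alpha^{i+1}(h)\alpha^i(h')$ whenever $0\le i<c$, $h\in A^1_{ab}$ and $h'\in A^1_{b1}$. So $\grp{AA\m}$ contains $\alpha H_c$, and $A$ is filling by Lemma~\ref{noncyclic}.

By iteration, $g^{(c+2)j}(E_1)$ has depth at least $j$. A natural edge has depth $0$, so Lemma~\ref{localization} gives $d(S,\gamma^{(c+2)j}S)\ge j-2$ for all $j$.
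\end{proof}

\section{Band complexes and pruning}\label{sec-pruning}

Throughout this section, $R$ and $T$ are Cayley trees with $d(R,T)\ge3$.

\subsection{The band complex}

Let $M$ be a splitting on which $F$ acts freely. Edges $e\subseteq R$ and $\eps\subseteq M$ \emph{cross} if each side of $e$ meets each side of $\eps$. The squares $e\times\eps$ given by crossing pairs are the squares of the core of $R\times M$ \cite{Gui05}. As in \cite[Section~7]{GH19}, we regard the core as a foliated band complex.

\begin{de}[\textbf{\emph{Leaves and bands}}]
The \emph{leaf} $K_e(M)\subseteq M$ is the union of the edges that cross $e$. For a segment $I\subseteq M$, we denote by $J(I)\subseteq R$ the union of the edges that cross every edge of $I$.
\end{de}

The leaf $K_e(M)$ consists of the edges spanned both by $e^+$ and by $e^-$. So it is a finite subtree, and it contains every edge of $M$ implied by another leaf $K_e(M')$. The same holds with the roles of the two trees exchanged; in particular $J(I)$ is a finite subtree. If $J(\eps)$ is empty, then the one-edge splitting defined by $\eps$ is compatible with $R$ \cite{Gui05}, and $d(M,R)\le2$.

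\subsection{The pruning process}

We use a simplicial version of the process of \cite[Section~8]{GH19}. It can also be described as surgery on spheres \cite{CQR17}.

Let $\eps=[u,v]$ be an edge of a leaf $K_e(M)$ such that $v$ is a terminal vertex of this leaf, and let $\eps^+$ be the side of $\eps$ towards $v$. No other edge at $v$ crosses $e$, so the far side of each of these edges lies in $e^+$ or in $e^-$. Both cases occur. Split $v$ accordingly into two vertices $v',v''$, and $\eps$ into two edges $\eps'=[u,v']$ and $\eps''=[u,v'']$. Doing so equivariantly gives a splitting $M'$ and a fold $M'\to M$. The sets $\eps^+\cap e^+$ and $\eps^+\cap e^-$ are sides of $\eps'$ and $\eps''$, and the other edges keep their sides.

\begin{lemma}\label{embed}
For every edge $e_1$ of $R$, the fold embeds $K_{e_1}(M')$ into $K_{e_1}(M)$. The number of orbits of crossing pairs is smaller for $M'$ than for $M$.
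\end{lemma}

\begin{proof}
One side of $e$ is contained in a side of $e_1$, so $\eps'$ and $\eps''$ cannot both cross $e_1$.

Suppose that $\eps$ does not cross $e_1$. If $\eps^+$ lies in a side of $e_1$, then neither new edge crosses $e_1$. Otherwise, say $\eps^-\subseteq e_1^+$. Then $e_1^+$ meets both sides of $e$, so $e_1^-$ lies in one side of $e$. Thus $e_1^-$ is contained in $\eps^+\cap e^+$ or in $\eps^+\cap e^-$, and again neither new edge crosses $e_1$.

This proves the first assertion. The second follows because neither new edge crosses $e$.
\end{proof}

Start from $T$, repeat this operation, and stop just before reaching a tree at distance at most $2$ from $R$. We fix one such sequence and call its terms \emph{stages}. The last stage is at distance $3$ from $R$. For $D\le d(R,T)-3$, let $M(D)$ be the first stage at distance $D$ from $T$. We write $f$ for the map from any stage to $T$. By Lemma~\ref{embed}, segments in leaves are legal.

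\begin{lemma}\label{foldable}
For every stage $M$, the map $f:M\to T$ is foldable. In particular, the stages form a fold path.
\end{lemma}

\begin{proof}
Suppose that all edges $\eps_1,\dots,\eps_n$ at some vertex have the same image. Let $Y_i\subseteq R$ be the subtree spanned by the far side of $\eps_i$. An edge of $Y_i\cap Y_j$, with $i\ne j$, would cross both $\eps_i$ and $\eps_j$, contradicting that leaves are legal. So the $Y_i$ have pairwise no common edge.

An outermost $Y_i$ then has no edge in the convex hull of the others. This means that $J(\eps_i)$ is empty, contradicting $d(M,R)\ge3$.
\end{proof}

\begin{lemma}\label{stages}
Let $M$ be a stage, let $D=d(M,T)$, and let $C$ be given by Proposition~\ref{progress}.
\begin{enumerate}
\item Two legal segments of $M$ with the same image share an edge, provided that this image has depth $\ge D+2$.
\item If a legal segment $V\subseteq M$ of depth $\ge D+2$ is implied by a segment $I\subseteq T$, then $f(V)$ and $I$ share an edge.
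\item If $I$ is a segment in $K_e(T)$, then $I\setminus f(K_e(M))$ has at most two components, each of depth $<2D+2$.
\item Some natural edge of $M$ has an image of depth $\ge\lfloor D/C\rfloor$.
\item Every nondegenerate legal segment $V\subseteq M$ satisfies $\dep\, f(V)\le\dep\, V+D+2$. If $\dep\, V\ge3$, then $\dep\, f(V)\ge\dep\, V-3+\lfloor D/C\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. By Lemma~\ref{localization}, the first segment contains an edge implied by the common image. This edge lies on a legal line extending the second segment, and its image shows that it lies in that segment.

2. By Lemma~\ref{localization}, $V$ implies an edge of $f(V)$. This edge is implied by $I$, so it lies in $I$.

3. Since $f(K_e(M))$ is a subtree, there are at most two components. A component of depth $\ge2D+2$ would imply a segment of depth $\ge D+2$ in $K_e(M)$, contradicting Assertion~2.

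4. Let $n=\lfloor D/C\rfloor$, which we can assume to be positive. Apply Proposition~\ref{progress} to consecutive terms of the sequence $T,M(C),\dots,M((n-1)C),M$. We obtain natural edges $E_0,\dots,E_n$ in these trees, and filling sets $A_i$, such that
\begin{equation}\label{tiles}
A_i\, f(E_{i-1})\subseteq f(E_i)\qquad(1\le i\le n).
\end{equation}

5. The first inequality follows from Lemma~\ref{localization}. For the second, consider a tower of maximal height in $V$. By Lemma~\ref{segments}(3), the convex hull of its bottom three levels contains a translate of the natural edge from Assertion~4.
\end{proof}

\begin{lemma}\label{rectangle}
If $d(R,T)\ge2kC+3$, there is a segment $I\subseteq T$ such that $I$ and $J(I)$ both have depth at least $k$.
\end{lemma}

\begin{proof}
Use \eqref{tiles} with $n=2k$. The natural edge $E_n$ lies in the leaf of some edge $e\subseteq R$, so $f(E_n)\subseteq K_e(T)$. Let $I=f(E_k)$. Then $A_n\cdots A_{k+1}I\subseteq K_e(T)$, so $J(I)$ contains the tower $A_{k+1}\m\cdots A_n\m e$.
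\end{proof}

\section{Singular directions}\label{sec-singular}

\subsection{The limiting tree}

In this section and the next, we fix sequences of Cayley trees $R_k,T_k$ with $d(R_k,T_k)\to\infty$, and a non-principal ultrafilter on $\mathbb{N}$. We denote by $R$, $T$ and $\bF$ the ultraproducts of the $R_k$, of the $T_k$ and of copies of $F$.

Vertices, segments, lines, stages, filling sets and automorphisms now mean sequences of such objects, modulo the ultrafilter. Depths and distances are sequences of integers, called \emph{finite} if they are almost surely bounded and \emph{infinite} otherwise. The previous lemmas apply coordinatewise.

A set or a property is \emph{internal} if it is defined coordinatewise. Induction is valid for internal properties. An internal property which holds for all finite integers holds up to some infinite integer. Countably many infinite integers have an infinite lower bound, so the same is true for countably many properties at once. We refer to this as \emph{overspill}.

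A segment of $T$ is \emph{long} if its depth is infinite, and \emph{short} otherwise. By Lemma~\ref{segments}(2), being joined by a short segment is an equivalence relation on vertices, with convex classes. Let $\ol T$ be the quotient, and let $\ol x$ and $\ol I$ denote the images of a vertex $x$ and a segment $I$. Every long segment is a concatenation of two long segments. A \emph{direction} at $\ol x$ is a germ of nondegenerate segments of $\ol T$ starting at $\ol x$.

\begin{lemma}\label{trivial-stab}
Directions of $\ol T$ have trivial stabilizer in $\bF$.
\end{lemma}

\begin{proof}
Suppose that $g\neq1$ fixes the initial direction of a long segment $I$. After short initial parts, $I$ and $gI$ overlap in a long segment with the same orientation. This overlap lies in the axis of $g$. A fundamental domain of the axis is contained in a translate of one of the two short initial parts. This contradicts Lemma~\ref{segments}(4).
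\end{proof}

Fix a torsion-free subgroup $\Gamma$ of finite index in $\Out(F)$. Let $\bH$ be the group of sequences $\gamma$ in $\Gamma$ such that $d(T,\gamma T)$ and $d(R,\gamma R)$ are finite. Let $\widetilde\bH$ be the group of sequences of automorphisms representing them. It contains $\bF$ as its group of inner automorphisms, and it acts on lines of $T$ through their endpoints.

For $\alpha\in\widetilde\bH$ representing $\gamma$ and a long segment $I\subseteq T$, we let
$$\alpha_*I=\bigcap_{\ell\supseteq I}\alpha(\ell),$$
where $\ell$ ranges over lines. This is the segment of $T$ implied by $\alpha I\subseteq\gamma T$. By Lemma~\ref{lipschitz},
\begin{equation}\label{transport}
\dep\,\alpha_*I\ \ge\ \dep\, I-d(T,\gamma T).
\end{equation}

\begin{lemma}\label{action}
The action of $\bF$ on $\ol T$ extends to an action of $\widetilde\bH$ which sends segments to segments and is compatible with the action on lines. For every long segment $I$, the image of $\alpha_*I$ in $\ol T$ is $\alpha(\ol I)$.
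\end{lemma}

\begin{proof}
For ends $a,b,c,c'$ of $T$, write $ab|cc'$ if a long segment separates $\{a,b\}$ from $\{c,c'\}$. Any edge implied by this segment also separates the two pairs. So $\widetilde\bH$ preserves this relation, by Lemma~\ref{lipschitz}.

Every vertex $x$ is the center of a triple of ends. The point $\ol x$ lies on the image of the line $(c,c')$ if and only if no two members $a,b$ of the triple satisfy $ab|cc'$. Let $\alpha(\ol x)$ be the class of the center of the image triple. Then $\ol x\in\ol\ell$ if and only if $\alpha(\ol x)\in\ol{\alpha(\ell)}$. A point or a segment of $\ol T$ is the intersection of the lines that contain it. Hence the action is well defined and preserves segments.

Finally, in each coordinate $\alpha_*I$ is the intersection of at most three of the lines $\alpha(\ell)$. So its image contains $\alpha(\ol I)$. The reverse inclusion follows by considering two lines whose intersection is $I$.
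\end{proof}

\subsection{Regular segments and singular directions}

\begin{de}[\textbf{\emph{Singular directions}}]
A long segment $I\subseteq T$ is \emph{regular} if $J(I)$ has infinite depth.
\\ A \emph{singular pair} $P$ consists of two regular segments $I,I'$ and an orientation of $U_P=I\cap I'$. We require that $U_P$ be long, and that both $I$ and $I'$ continue by a long segment beyond the initial vertex $x_P$ of $U_P$.
\\ The initial direction $\eta_P$ of $\ol{U_P}$ is then called a \emph{singular direction}.
\end{de}

\begin{lemma}\label{exist}
The set of singular directions is non-empty and $\widetilde\bH$-invariant.
\end{lemma}

\begin{proof}
Let $I$ be regular, and let $\alpha\in\widetilde\bH$ represent $\gamma$. By Lemma~\ref{lipschitz}, $\alpha J(I)\subseteq\gamma R$ implies a tower of infinite height in $R$. The edges of this tower cross all edges of $\alpha I$, hence all edges of $\alpha_*I$. So $\alpha_*I$ is regular, and invariance follows from Lemma~\ref{action}.

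By Lemma~\ref{rectangle}, there is a regular segment $I$. By Lemma~\ref{segments}(1), there are a long segment $B$ and a filling set $A$ such that $I$ contains five translates of the convex hull $B'$ of $AB$, pairwise without common edge. We can assume that the middle one is $B'$.

The regular segments $a\m I$, for $a\in A$, all contain $B$. Suppose that they all contain the same extension $W$ of $B$ by the length of $B'$ on each side. Then every translate $aW\subseteq I$ contains $B'$, contradicting Lemma~\ref{segments}(1). So two of them diverge earlier. Each of the two contains a translate of $B'$ beyond the point of divergence, so they form a singular pair.
\end{proof}

The following statement is the analogue, in our setting, of the finiteness of orbits of leaves with three ends. Its second part says that regular segments merging into a singular direction have all merged by a definite vertex.

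\begin{theo}\label{finite-singular}
There are finitely many $\bF$-orbits of singular directions.
\\ Let $\eta$ be a singular direction at $\ol x$. Say that a regular segment $I$ \emph{passes through} $\eta$ if $\ol I$ contains $\eta$ and has $\ol x$ in its interior. Then some vertex $x^*$ in the class $\ol x$ belongs to every regular segment passing through $\eta$.
\end{theo}

\subsection{Persistent vertices}

\begin{lemma}\label{long-edge}
Let $M$ be a stage at infinite distance from $T$, and let $V\subseteq M$ be an oriented legal segment with long image. Then there is a natural edge $E$ such that $f(V\cap E)$ is long, and the part of $V$ before $E$ has short image.
\end{lemma}

\begin{proof}
There are at most $3N$ orbits of natural edges. So those with short image have images of depth at most some finite $s$. It suffices to show that a legal segment $V'$ made of such natural edges has short image.

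By Lemma~\ref{stages}(4), there are a finite $D$ and a natural edge $E'\subseteq M(D)$ whose image has depth greater than $s+6N$. Consider the images in $M(D)$ of the natural edges of $M$ that are short in $T$. None of them contains $E'$. So each one that shares an edge with $E'$ has an endpoint in the interior of $E'$, and there are at most $6N$ of these. By Lemma~\ref{segments}(2), they do not cover $E'$.

The image of $V'$ in $M(D)$ therefore misses an orbit of edges, so its depth is at most $0$. By Lemma~\ref{stages}(5), $f(V')$ is short.
\end{proof}

\begin{de}[\textbf{\emph{Persistent vertices}}]
Let $P$ be a singular pair. A vertex $y\in U_P$ with $\ol y=\ol{x_P}$ is \emph{persistent} for $P$ if, for every finite $D$, some legal segment of $M(D)$ starting at a natural vertex maps onto a long subsegment of $U_P$ starting at $y$.
\end{de}

\begin{lemma}\label{persistent}
Let $(P_j)_{j\in\mathbb{N}}$ be singular pairs, and let $y_j$ be persistent for $P_j$. There is a stage $M$ with the following property. For every $j$, there is an oriented natural edge $E\subseteq M$ such that $f(E)$ is long, has initial direction $\eta_{P_j}$, and starts on $U_{P_j}$ at or after $y_j$.
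\end{lemma}

\begin{proof}
By overspill, there is an infinite $D$ such that for every $j$, some legal segment of $M(D)$ starting at a natural vertex maps onto a subsegment of $U_{P_j}$ which starts at $y_j$ and has depth at least $D$. Apply Lemma~\ref{long-edge} to these segments.
\end{proof}

For each regular segment $I$ under consideration, choose an edge $e\subseteq J(I)$. Let $D$ be finite. By Lemma~\ref{stages}(3), after removing short ends, $I$ lifts to a segment $\tilde I\subseteq K_e(M(D))$.

Let $P=(I,I')$ be a singular pair. By Lemma~\ref{stages}(1), the segment $\tilde I\cap\tilde I'$ maps onto $U_P$ minus short ends. We denote its initial vertex by $v_P(D)$. This is a natural vertex of $M(D)$, since the two lifts diverge there.

\begin{lemma}\label{capture}
There is a constant $c$ with the following property. Let $\calp$ be a finite set of singular pairs, none of which has a persistent vertex. Then for all large finite $D$, the pairs $(v_P(D),\eta_P)$ with $P\in\calp$ lie in at most $c$ orbits under $\bF$.
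\end{lemma}

\begin{proof}
Let $P=(I,I')\in\calp$, with chosen edges $e,e'\subseteq R$. Since $x_P$ is not persistent, we have $f(v_P(D))\ne x_P$ for some finite $D$. This remains true for larger $D$, because the overlap of the lifts at a later stage maps into their overlap at an earlier one. Fix $D$ large enough for all $P\in\calp$, and write $v_P=v_P(D)$.

The edges $\eps\subseteq\tilde I$ and $\eps'\subseteq\tilde I'$ that precede $v_P$ have the same image in $T$. Leaves are legal, so the subtrees $J(\eps)$ and $J(\eps')$ of $R$ have no common edge. Let $p$ be the vertex of $J(\eps)$ closest to $J(\eps')$. We have $e\subseteq J(\eps)$ and $e'\subseteq J(\eps')$, so the convex hull of $e\cup e'$ contains an edge $e''$ incident on $p$. Since $J(U_P)$ is a subtree containing $e$ and $e'$, we get
$$U_P\subseteq K_{e''}(T).$$

The triple $(\eps,\eps',e'')$ consists of a turn at a natural vertex of $M(D)$ and one of the $2N$ edges at a vertex determined by this turn. So such triples lie in a bounded number $c'$ of orbits. We let $c=2c'$.

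Suppose that the conclusion fails. After translating, we find three pairs $P_1,P_2,P_3$ with the same triple, hence the same vertex $v$, and with distinct directions $\eta_{P_i}$. The three segments $U_{P_i}$ contain $f(v)$ and lie in the single leaf $K_{e''}(T)$. Their terminal vertices span a tripod with three long legs. Its center $y$ is in the class of $f(v)$ and lies on some $U_{P_i}$.

By Lemma~\ref{stages}(3), this tripod lifts, up to short ends, to the leaf of $e''$ in every stage at finite distance from $T$. The center of the lift is a natural vertex. So $y$ is persistent for $P_i$, a contradiction.
\end{proof}

\subsection{Finiteness of singular directions: end of the proof}

\begin{proof}[Proof of Theorem~\ref{finite-singular}]
Consider a sequence of singular pairs whose directions lie in distinct orbits. By Lemma~\ref{capture}, at most $c$ of them have no persistent vertex. By Lemma~\ref{persistent}, at most $6N$ of them have one. So the sequence is finite, which proves the first assertion.

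Now fix a regular segment $I_0$ passing through $\eta$, oriented by $\eta$, and a vertex $x\in I_0$ in the class $\ol x$. Suppose that the second assertion fails. Then there are regular segments $I_j$ passing through $\eta$, for $j\ge1$, which join $I_0$ at successive vertices $x_j$ after $x$. All $x_j$ are in the class $\ol x$, and the depths of the segments $[x,x_j]$ are unbounded. For $i<j$, the pair $(I_i,I_j)$ is singular, with initial vertex $x_j$ and direction $\eta$.

Fix $j_0$, and let $\calp$ be the set of pairs $(I_i,I_j)$ with $j_0\le i<j\le j_0+2N(c+1)$. For every finite $D$, the lifts $\tilde I_j\subseteq M(D)$ have a common edge, and any two of them diverge when followed backwards from this edge. Vertices of $M(D)$ have valence at most $2N$. Hence there are more than $c$ distinct vertices $v_P(D)$ with $P\in\calp$.

By Lemma~\ref{trivial-stab}, the corresponding pairs $(v_P(D),\eta)$ lie in distinct orbits. So by Lemma~\ref{capture}, some $P\in\calp$ has a persistent vertex. This vertex lies on $I_0$, after $x_{j_0}$.

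Apply Lemma~\ref{persistent} to the persistent vertices obtained for all $j_0$. In the resulting stage, only finitely many oriented natural edges have a long image with initial direction $\eta$, by Lemma~\ref{trivial-stab}. One of these images must therefore start on $I_0$, in the class $\ol x$, after all the vertices $x_j$. This is impossible, as the depths of the segments $[x,x_j]$ are unbounded.
\end{proof}

\section{Acylindricity}\label{sec-acyl}

We keep the notations of Section~\ref{sec-singular}. Fix a singular direction $\eta$ at a point $\ol x$, a regular segment $\rho^+$ passing through $\eta$, and a vertex $x^*$ given by Theorem~\ref{finite-singular}. Let $\rho$ be the part of $\rho^+$ which starts at $x^*$ in the direction $\eta$. We order $\rho$ and $\ol\rho$ starting from $x^*$.

Let $\bH_\eta\subseteq\bH$ be the stabilizer of the orbit $\bF\eta$. It has finite index by Theorem~\ref{finite-singular}. By Lemma~\ref{trivial-stab}, each of its elements has a unique representative fixing $\eta$. So we identify $\bH_\eta$ with the stabilizer of $\eta$ in $\widetilde\bH$. Each $\alpha\in\bH_\eta$ maps some nondegenerate initial segment of $\ol\rho$ increasingly onto another one.

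Since $\Gamma$ is torsion-free, Theorem~\ref{mccool} shows that an element of $\bH_\eta$ which fixes every element of a filling set is trivial.

\subsection{Ordering the stabilizer of a singular direction}

\begin{lemma}\label{recurrence}
For every long segment $Q\subseteq\rho$, there are a vertex $y\in\rho$ with $\ol y\ne\ol x$ and a filling set $A$ such that $A[x^*,y]\subseteq Q$.
\end{lemma}

\begin{proof}
Let $Q'\subseteq Q$ be a long segment obtained by removing two long ends. We use Lemma~\ref{stages}(3) and (5), together with overspill. They give an infinite $D$ such that $M(D)$ contains a legal segment $V$ mapping onto a long initial segment of $\rho$, and a legal segment of depth at least $4$ mapping into $Q'$.

By Lemma~\ref{long-edge} applied to $V$, there is a natural edge $E$ such that $f(E)$ contains a long segment $[y_0,y]\subseteq\rho$ with $\ol{y_0}=\ol x$. By Lemma~\ref{segments}(3), there is a filling set $A$ with $Af(E)\subseteq Q'$. For $a\in A$, the regular segment $a\m Q$ passes through $\eta$ and contains $y$. It also contains $x^*$, by Theorem~\ref{finite-singular}.
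\end{proof}

Given $\alpha\in\bH_\eta$, choose $z\in\rho$ with $\ol z\ne\ol x$ such that $[\ol x,\ol z]$ and its images under $\alpha^{\pm1}$ are proper initial segments of $\ol\rho$. For $y\in[x^*,z]$ with $\ol y\ne\ol x$, consider the internal set of \emph{returns}
$$\calr(y)=\{h\in\bF\mid h[x^*,y]\subseteq[x^*,z]\}.$$
Both orientations of $h[x^*,y]$ are allowed.

We order the translates of $[x^*,y]$ contained in $\rho$, and the corresponding elements $h$, by their position along $\rho$. Two translates with opposite orientations have no common edge. Together with Lemma~\ref{trivial-stab}, this shows that our order agrees with the order of the directions $h\eta$ along $\ol\rho$. It also shows that $h\mapsto hx^*$ is non-decreasing.

\begin{lemma}\label{monotone}
Assume that $\alpha\ol y>\ol y$. Then $\alpha(h)[x^*,y]\subseteq\rho$ for all $h\in\calr(y)$. The map $h\mapsto\alpha(h)$ is increasing on $\calr(y)$, and $\alpha(h)\ge h$.
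\end{lemma}

\begin{proof}
Applying $\alpha$ to $h[\ol x,\ol y]\subseteq[\ol x,\ol z]$ gives $\alpha(h)[\ol x,\alpha\ol y]\subseteq[\ol x,\alpha\ol z]$. So the regular segment $\alpha(h)\m\rho^+$ passes through $\eta$, and therefore contains $x^*$. It contains $y$ because $\alpha\ol y>\ol y$. Thus $\alpha(h)[x^*,y]\subseteq\rho^+$. If $h\neq1$, this translate avoids the class $\ol x$, so it lies in $\rho$.

The map is increasing because $\alpha(h)\eta=\alpha(h\eta)$. If $\alpha(h)<h$ for some $h$, take the least such $h$ in the internal set $\calr(y)$. Then $\alpha(h)$ is a smaller element of $\calr(y)$ with the same property, a contradiction.
\end{proof}

We say that $\alpha\in\bH_\eta$ is \emph{positive} if $\alpha\ne1$ and $\alpha\ol y\ge\ol y$ for all $\ol y$ in some nondegenerate initial segment of $\ol\rho$.

\begin{lemma}\label{order}
The positive elements form the positive cone of a bi-invariant total order on $\bH_\eta$. If $\alpha$ is positive, every nondegenerate initial segment of $\ol\rho$ contains a point with $\alpha\ol y>\ol y$.
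\end{lemma}

\begin{proof}
Suppose that $\alpha$ fixes a nondegenerate initial segment of $\ol\rho$ pointwise. Then $\alpha(h)=h$ whenever $h\eta$ lies in this segment, by Lemma~\ref{trivial-stab}. These elements include a filling set by Lemma~\ref{recurrence}, so $\alpha=1$.

Suppose next that every nondegenerate initial segment contains points with $\alpha\ol y>\ol y$ and points with $\alpha\m\ol y>\ol y$. Choose $y_0$ such that $\calr(y_0)$ is filling. It is contained in $\calr(y)$ for all $y\le y_0$. Lemma~\ref{monotone}, applied to $\alpha$ and to $\alpha\m$, shows that $\alpha$ fixes every element of $\calr(y_0)$. Again $\alpha=1$.

So for $\alpha\ne1$, exactly one of $\alpha$ and $\alpha\m$ is positive. Positivity is preserved by products and by conjugation, and the lemma follows.
\end{proof}

\subsection{Positive elements are loxodromic}

\begin{prop}\label{loxodromic}
Let $\alpha=(\alpha_k)\in\bH_\eta$ be positive. Then for almost every $k$, the outer class of $\alpha_k$ is loxodromic on $\ZS$.
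\end{prop}

The idea is to find a power of $\alpha$, possibly with infinite exponent, which stretches a segment over a filling set of its own translates. We keep track of this power by following the orbit of one return.

\begin{proof}
\textbf{Step 1: an orbit of returns.}
We choose vertices $u_1<u'_1<u_2<\dots<u_{14}<u'_{14}=z$ of $\rho$, with $\ol{u_1}\ne\ol x$, and filling sets $A_1,\dots,A_{13}$, such that
$$\dep[x^*,u'_i]-\dep[x^*,u_i]\ \text{ is infinite},\qquad A_i[x^*,u'_i]\subseteq[u'_i,u_{i+1}].$$
This is done by descending induction on $i$, using Lemma~\ref{recurrence}.

By Lemmas~\ref{recurrence} and~\ref{order}, there is $y<u_1$ with $\alpha\ol y>\ol y$ such that $[x^*,u_1]$ contains a filling set of translates of $[x^*,y]$. Since $\alpha\ne1$, one of the corresponding elements, say $g_0$, is not fixed by $\alpha$. Let $g_j=\alpha^j(g_0)$ and $y_j=g_jx^*$.

By Lemma~\ref{monotone} and induction, the $g_j$ form an increasing sequence in $\calr(y)$ until $g_j[x^*,y]$ passes beyond $z$. In this range the translates $g_j[x^*,y]$ all have the same orientation, so $\ol{y_{j+1}}=\alpha\ol{y_j}>\ol{y_j}$.

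By \eqref{transport}, the depth of $[x^*,y_j]$ increases by a finite amount at each step. Let $p_i$ be the first index at which it is at least $\dep[x^*,u_i]+2$. Lemma~\ref{segments}(2) shows that $g_{p_i}[x^*,y]\subseteq[u_i,u'_i]$. Setting $\nu=p_{14}$, it also shows that $g_j\in\calr(y)$ for all $j\le\nu+2$.

\medskip\noindent\textbf{Step 2: a good pair.}
Say that $(p,q)$, with $p+q\le\nu$, is \emph{good} if there is a filling set $A$ such that all elements of $A\cup Ag_p$ belong to $\calr(y)$ and lie between $g_p$ and $g_{p+q}$. This property is internal. By Step~1, $(p_i,p_{i+1}-p_i)$ is good for $i\le13$. By Lemma~\ref{monotone}, if $(p,q)$ is good and $p+q<\nu$, then $(p+1,q)$ is good.

We claim that there is a good pair with $p\ge3q$. Let $q_1=p_2-p_1$. If $4q_1\le\nu$, take the pair $(\max(p_1,3q_1),q_1)$. Otherwise, one of the twelve differences $p_{i+1}-p_i$ with $2\le i\le13$ is less than $q_1/3$. Since $p_i\ge q_1$, the pair $(p_i,p_{i+1}-p_i)$ works.

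\medskip\noindent\textbf{Step 3: conclusion.}
Fix such a pair $(p,q)$ and its filling set $A$, and let $U=[y_0,y_p]$. Then $AU\subseteq[y_p,y_{p+q}]$.

Let $0\le t<q$, and let $\ell$ be a line containing $[y_{3t},y_{p+t}]$. The image of $\alpha^2(\ell)$ in $\ol T$ contains the classes of $y_{3t+2}$ and $y_{p+t+2}$. So $\alpha^2(\ell)$ contains $[y_{3t+3},y_{p+t+1}]$. This implication is internal, so we can iterate it $q$ times. Setting $\theta=\alpha^{2q}$, we obtain
$$\ell\supseteq U\quad\Longrightarrow\quad\theta(\ell)\supseteq[y_{3q},y_{p+q}]\supseteq AU.$$

Fix a coordinate $k$ in which this holds, and drop it from the notation. By induction, for all $j\in\mathbb{N}$ and every line $\ell\supseteq U$, the line $\theta^j(\ell)$ contains $\theta^{j-1}(A)\cdots\theta(A)AU$. Choose two lines of $T$ whose intersection is $U$. In $\theta^{-j}T$ their intersection has depth at least $j$. Lemma~\ref{lipschitz} gives $d(T,\theta^{-j}T)\ge j-\dep\, U$, so $\theta$ is loxodromic.
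\end{proof}

\subsection{The direction of translation}

Let $X$ be the set of points at finite distance from $T$ in the ultrapower of $\ZS$. This is a hyperbolic graph. Geodesics from $T_k$ to $R_k$ define a ray in $X$, whose endpoint $\xi\in\partial X$ is fixed by $\bH$.

Let $\beta:\bH\to\mathbb{R}$ be the Busemann quasicharacter at $\xi$ (see \cite[Section~3]{CCMT15}). It is a homogeneous quasimorphism, and $|\beta(\gamma)|$ is the stable translation length of $\gamma$ on $X$. We choose the sign so that $\beta(\gamma)>0$ when $\gamma$ translates towards $\xi$.

\begin{prop}\label{sign}
Every positive element $\alpha\in\bH_\eta$ satisfies $\beta(\alpha)\ge\tau$.
\end{prop}

\begin{proof}
Let $\gamma$ be the outer class of $\alpha$. By Propositions~\ref{loxodromic} and~\ref{translation}, we have $d(T,\gamma^jT)\ge j\tau$ for all $j\in\mathbb{N}$. So $|\beta(\alpha)|\ge\tau$.

Assume towards a contradiction that $\gamma\m$ translates towards $\xi$. By Theorem~\ref{hyperbolic} and Lemma~\ref{foldable}, there are a finite constant $b$ and stages $M_j$ with $d(\gamma^{-j}T,M_j)\le b$ for all $j\in\mathbb{N}$. The distances $D_j=d(T,M_j)$ are finite and tend to infinity.

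Fix $j$. Since $\alpha^j$ is positive, there is a long initial segment $I$ of $\rho$ with $\alpha^j(\ol I)\supseteq\ol I$. Then $(\alpha^j)_*I$ contains $I$ up to two short ends, so its depth is at least $\dep\, I-2$. In other words, $I$ implies a segment of that depth in $\gamma^{-j}T$. It therefore implies a segment $V\subseteq M_j$ of depth at least $\dep\, I-2-b$.

As $I$ lies in a leaf, so does $V$, and $V$ is legal. By Lemma~\ref{stages}(2), removing two ends of finite depth from $V$ leaves a segment $V'$ with $f(V')\subseteq I$. We have $\dep\, V'\ge\dep\, V-2$, so Lemma~\ref{stages}(5) gives
$$\dep\, I\ \ge\ \dep\, f(V')\ \ge\ \dep\, I-b-7+\lfloor D_j/C\rfloor.$$
This is false for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-acyl}]
Assume that the action is not acylindrical. Recall that Cayley trees are coarsely dense in $\ZS$ and that $\Gamma$ has finite index. So there are $r>0$ and Cayley trees $R_k,T_k$ with $d(R_k,T_k)\to\infty$, such that at least $k$ elements of $\Gamma$ move both $R_k$ and $T_k$ by at most $r$.

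Apply the above constructions to these sequences. Infinitely many elements of $\bH$ move $T$ by at most $r$. Since $\bH_\eta$ has finite index, it contains infinitely many elements with $|\beta|\le2r$.

Choose $n+1$ of them, say $\alpha_0<\dots<\alpha_n$, and let $\delta$ be the least of the positive elements $\alpha_{i-1}\m\alpha_i$. The order is bi-invariant, so $\delta^n\le\alpha_0\m\alpha_n$. Let $\Delta$ be the defect of $\beta$. Proposition~\ref{sign} gives
$$0\ \le\ \beta(\delta^{-n}\alpha_0\m\alpha_n)\ \le\ -n\tau+4r+2\Delta.$$
This is a contradiction for large $n$.
\end{proof}

\section{The largest acylindrical action}\label{sec-largest}

\begin{proof}[Proof of Theorem~\ref{intro-largest}]
Let $\Out(F)$ act acylindrically on a $\delta$-hyperbolic geodesic space $Y$. For a subgroup $H$ with bounded orbits, let $\Fix(H)$ be the set of points whose $H$-orbit has diameter at most $10\delta+1$. This set is non-empty. By acylindricity, there is $L$ such that $\Fix(H)$ has diameter at most $L$ whenever $H$ is infinite. In particular, the normalizer of an infinite subgroup with bounded orbits also has bounded orbits.

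We claim that $\Stab(S)$ is infinite and has bounded orbits for every one-edge splitting $S$.

Suppose first that $S$ is free. If it is an HNN extension, or a free product of two non-cyclic groups, then its twists form a normal subgroup of $\Stab(S)$ which is a direct product of two non-abelian free groups. Such a product is neither virtually cyclic nor acylindrically hyperbolic, so it has bounded orbits \cite{Osi16}. If $S$ has the form $A*\mathbb{Z}$, its stabilizer is infinite and preserves the HNN extension with vertex group $A$. The claim follows in these cases.

Suppose now that $S$ has a maximal cyclic edge group. Its Dehn twist has infinite order and generates a normal subgroup of $\Stab(S)$. It is a twist of every two-edge refinement of $S$, so it fixes every one-edge splitting compatible with $S$. One of these is free, so the twist has bounded orbits. The claim follows again.

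The assignment $S\mapsto\Fix(\Stab(S))$ is therefore an equivariant map from one-edge splittings to non-empty subsets of $Y$ of diameter at most $L$. Let $S$ and $S'$ be compatible. If one of them has a cyclic edge group, then $H=\Stab(S)\cap\Stab(S')$ is infinite. Both subsets then lie in $\Fix(H)$, so they are at distance at most $L$. There are only finitely many orbits of compatible pairs of one-edge free splittings, so the distance is bounded in the remaining case too. This gives the required coarsely Lipschitz map $\ZS\to Y$.

The action on $\ZS$ is cobounded, and it is acylindrical by Theorem~\ref{intro-acyl}. So it is the largest acylindrical action. Finally, an element which is loxodromic on $Y$ is loxodromic on $\ZS$, because the map is coarsely Lipschitz.
\end{proof}

\end{document}
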